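\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage,url,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{hyp}{Hypothesis (S)}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ad}{{\mathbf A}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\frakD}{{\mathfrak D}}
\newcommand{\Sha}{{\mathrm{III}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
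\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Transcendental Brauer elements and rational points on genus one fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Swinnerton-Dyer's method produces rational points on genus $1$ fibrations whose Jacobian has rational $2$-torsion, under a condition that leaves no role for transcendental Brauer classes. For non-isotrivial fibrations, we replace this condition by one that allows any number of classes of order $2$. We show that the Brauer--Manin obstruction is then the only obstruction to the Hasse principle, given a form of Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Over $\Q$, for rational singular fibers and generic rank $0$, recent theorems supply both hypotheses. The same argument shows, over any number field, that the rank fails to jump in infinitely many fibers of every non-isotrivial elliptic K3 surface with rational $2$-torsion and rational singular fibers.
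\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and $X$ a smooth projective surface over $k$. Manin~\cite{Man71} used the Brauer group $\Br X$ to cut out a set $X(\Ad_k)^{\Br}$ of adelic points that contains $X(k)$. A class in $\Br X$ is \defi{transcendental} if it survives in $\Br \overline{X}$. Two problems arise.
\begin{enumerate}
\item Find the elements of $\Br X$, including the transcendental ones.
\item Decide whether $X(\Ad_k)^{\Br}\neq\emptyset$ implies $X(k)\neq\emptyset$.
\end{enumerate}
Much of the interest of the first problem comes from the second. For K3 surfaces, Skorobogatov has conjectured that the implication in (2) always holds; see~\cite[Conj.~14.3.12]{CTS21}.

When $X$ has a genus $1$ fibration over $\PP^1$, both problems have been studied by $2$-descent. Descent on the generic fiber produces transcendental classes~\cite{Wit04, Ier10, Vir12}. Descent on well chosen closed fibers produces rational points, if one grants Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. This second method is due to Swinnerton-Dyer~\cite{SD95} and was developed in~\cite{CSS98, BSD01, Wit07}. Over $\Q$, Colliot-Th\'el\`ene and Skorobogatov~\cite{CTS26} recently removed both hypotheses from the main result of~\cite{CSS98} when the singular fibers are rational.

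The two descents work against each other. Swinnerton-Dyer's method uses auxiliary primes to remove all unwanted elements from the Selmer group of a fiber, and an element that comes from $\Br X$ cannot be removed in this way. The results above therefore assume \defi{Condition (D)} of~\cite{CSS98}, or a variant of it, which excludes such elements. For Kummer varieties, where the fibers are quadratic twists of one another, Harpaz~\cite{Harpaz19} and Morgan~\cite{Mor25} have gone further by also controlling the Cassels--Tate pairing.

In this paper we treat fibrations with nonconstant $j$-invariant, and we keep the elements that come from $\Br X$. For each of them we add, when necessary, a new Selmer element that pairs nontrivially with it. The Brauer--Manin condition, transcendental part included, is what allows the class of the fiber itself to remain orthogonal to everything.

We need some notation to state the results. Let $\pi\colon X\to\PP^1_k$ be a relatively minimal genus $1$ fibration without multiple fibers. Let $K=k(t)$, let $E/K$ be the Jacobian of the generic fiber, and let $\xi\in\HH^1(K,E)$ be the class of the generic fiber. \emph{We assume throughout that $E[2]\subseteq E(K)$ and that $j(E)\notin k$.} For each singular fiber $X_M$, fix a finite extension $L_M$ of the residue field of $M$ over which $X_M$ is \defi{split}, i.e., has a geometrically irreducible component of multiplicity $1$. Let
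\[
\frakD\subseteq \HH^1(K,E)\{2\}
\]
be the group of classes whose minimal model has no multiple fiber, and has a fiber at $M$ that is split over $L_M$ for every such $M$. If $\xi$ has $2$-power order, then $\xi\in\frakD$, and $\frakD/\langle\xi\rangle$ contains the $2$-primary part of $\Br X/(\Br X\cap\pi^*\Br K)$ (Remark~\ref{rem:Br}). Condition (D) requires that $\frakD[2]=\langle\xi\rangle$.

\begin{theorem}\label{thm:main}
Assume that $\xi\neq0$ has $2$-power order and that
\begin{equation}\label{eq:cyclic}
\langle\xi\rangle+2\frakD \textup{ is cyclic;}
\end{equation}
this holds, for instance, if $\frakD/\langle\xi\rangle$ has no element of order $4$. Assume also either that $k=\Q$ and all singular fibers lie over rational points, or that Hypothesis~\textup{(S)} of \S\ref{sec:W} holds.

Let $(P_v)\in X(\Ad_k)^{\Br}$. Then there are infinitely many $t\in\PP^1(k)$, as close as we like to $\pi(P_v)$ at any finite set of finite places, such that
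\begin{enumerate}
\item $X_t$ is smooth and everywhere locally soluble,
\item the class of $X_t$ lies in the maximal divisible subgroup of $\Sha(E_t)\{2\}$, and
\item $\Sel_{2^\infty}(E_t)$ has corank $\rank E(K)+1$.
\end{enumerate}
In particular, if the groups $\Sha(E_t)\{2\}$ are finite, then $X(k)$ is Zariski dense in $X$.
\end{theorem}

Hypothesis (S) is Schinzel's hypothesis with Frobenius conditions on the primes. There is no restriction on the size of $\frakD[2]$, on the Kodaira types, or on the rank of $E(K)$. To our knowledge, this is the first sufficiency theorem for non-isotrivial genus $1$ fibrations over number fields in which transcendental classes enter the obstruction.

A recent preprint of OpenAI~\cite{OA} proves that $\Sha$ is finite for every elliptic curve over $\Q$ that has a rational point of order $2$ and $2^\infty$-Selmer corank at most $1$. We use it only in the following corollary.

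\begin{cor}\label{cor:Q}
Let $k=\Q$, and assume that all singular fibers lie over rational points.
\begin{enumerate}
\item Suppose that $E(K)$ is finite, $\xi$ has $2$-power order, and~\eqref{eq:cyclic} holds. Then $X(\Q)\neq\emptyset$ if and only if $X(\Ad_\Q)^{\Br}\neq\emptyset$.
\item Suppose that $E$ has no point of order $4$ over $\overline{\Q}(t)$. For all but finitely many squarefree integers $d$, the same equivalence holds for \emph{every} genus $1$ fibration of $2$-power period, without multiple fibers, whose Jacobian is the quadratic twist $E^d$.
\end{enumerate}
\end{cor}

When $\pi$ has a section, the argument controls ranks, and Brauer classes of every order are allowed.

\begin{theorem}\label{thm:rank}
Let $k$ be any number field. Assume that $\pi$ has a section, that all singular fibers lie over $k$-points, and that $(\Br\overline{X})^{G_k}\{2\}$ is finite. Then the set of $t\in\PP^1(k)$ such that
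\[
\rank E_t(k)=\rank E(K)\quad\textup{and}\quad \Sha(E_t)\{2\}\textup{ is finite}
\]
is dense in $\prod_{v\nmid\infty}\PP^1(k_v)$.
\end{theorem}

The finiteness assumption is predicted by the Tate conjecture, and it holds for all K3 surfaces~\cite{SZ08}. The existence of infinitely many fibers where the rank does not jump is a well known problem; see~\cite{CP23}. Koymans and Pagano~\cite{KP25} and Zywina~\cite{Zyw25, Zyw26} have found such fibers in families where a first descent is sharp. In Theorem~\ref{thm:rank} the first descent need not be sharp, because of the Brauer group.

We have not been able to remove~\eqref{eq:cyclic} from Theorem~\ref{thm:main}. Without it, $\Sha(E_t)$ can contain elements of order $4$ whose pairing with $X_t$ we do not control.

\subsection*{Outline}
In \S\ref{sec:W} we define the variety $W$ from which $t$ will be chosen, and we discuss Hypothesis (S). Local conditions are computed in \S\ref{sec:local}. In \S\ref{sec:CT} we express the Cassels--Tate pairing of the fibers in terms of $W$. The main step is Theorem~\ref{thm:control} in \S\ref{sec:Selmer}, which produces a fiber with prescribed Selmer group and prescribed pairings. We deduce the results above in \S\ref{sec:proofs}.

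\subsection*{Notation}
We write $G_k$ for the absolute Galois group, $A\{2\}$ for the $2$-primary torsion of an abelian group $A$, and $F^\times/2$ for $F^\times/F^{\times2}$. In a local field of odd residue characteristic, $\eps$ is a nonsquare unit. The Cassels--Tate pairing is written $\langle\ ,\ \rangle$. It is alternating, and its kernel on $\Sha\{2\}$ is the maximal divisible subgroup.

Let $V=E[2]=\{0,e_1,e_2,e_3\}$, so that $\HH^1(F,V)=F^\times/2\otimes V$ for every field $F\supseteq k$. For $a\in\HH^1(F,V)$ and $e\in V$, let $a^e\in F^\times/2$ be the contraction of $a$ with $e$ under the Weil pairing. We write $(\ ,\ )_v$, additively, for the Hilbert symbol, for the cup product
\[
(f\otimes e_1+g\otimes e_2,\ f'\otimes e_1+g'\otimes e_2)_v=(f,g')_v+(g,f')_v,
\]
and for Tate's perfect pairing between $\HH^1(k_v,E_t)[2]$ and $E_t(k_v)/2$. The last two are compatible.

Choose the coordinate $t=\lambda/\mu$ so that the fiber at $\infty$ is smooth. Let $\calM$ be the set of closed points with singular fiber. If none of them is rational, add a rational point $M\neq\infty$ to $\calM$, with $L_M=k$. Then $U=\PP^1\setminus\calM$ is isomorphic to an open subset of $\A^1$, and $E$ extends to an abelian scheme over $U$. For $M\in\calM$, let $\kappa_M$ be the residue field, let $\theta_M\in\kappa_M$ be the value of $t$, and let $F_M=\N_{\kappa_M/k}(\lambda-\theta_M\mu)$. We fix a minimal model
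\[
y^2=(x-\gamma_1)(x-\gamma_2)(x-\gamma_3),\qquad e_i=(\gamma_i,0).
\]
The $\gamma_i\in k[\lambda,\mu]$ are forms of the same even degree, and each $\gamma_i-\gamma_j$ is a constant times a monomial in the $F_M$. The Kummer class $a$ of a point $(x,y)\notin V$ satisfies $a^{e_i}=x-\gamma_i$. Since $j(E)$ is nonconstant, for each $\{i,j,l\}=\{1,2,3\}$ there is an $M\in\calM$ at which $\gamma_j-\gamma_l$ vanishes to higher order than $\gamma_i-\gamma_j$. In particular $\#\calM\geq3$.

\section{Obtaining the parameter space}\label{sec:W}

For $\beta=(\beta_M)\in\prod_M\kappa_M^\times$, let $W=W(L,\beta)\subset\A^2\times\prod_M R_{L_M/k}\G_m$ be defined by
\[
\lambda-\theta_M\mu=\beta_M\N_{L_M/\kappa_M}(z_M),\qquad M\in\calM.
\]
Varieties of this kind are central to the fibration method of Harpaz and Wittenberg~\cite{HW16}. The map $\tau\colon W\to U$ given by $(\lambda:\mu)$ is a torsor under the torus
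\[
T=\Big\{(s,(u_M))\in\G_m\times\prod_M R_{L_M/k}\G_m : \N_{L_M/\kappa_M}(u_M)=s\textup{ for all }M\Big\}.
\]
By Hilbert's Theorem 90, every twist of this torsor by a class in $\HH^1(k,T)$ is of the form $W(L,\beta')$. If $a$ is a cohomology class on $U$, we abbreviate $a(\tau(w))$ to $a(w)$.

Over $\kbar$, the variety $W$ is the product of a torus and an open subset of $\A^2$, and the conjugates of the $z_M$ form a basis of $\kbar[W]^\times/\kbar^\times$. This basis is permuted by $G_k$, so
\begin{equation}\label{eq:H1W}
\Pic W=0\quad\textup{and}\quad \HH^1(W,V)=\Big(k^\times/2\oplus\bigoplus_M\F_2\cdot F_M\Big)\otimes V.
\end{equation}
Consider an element $a+\sum F_M\otimes x_M$ of this group, with $a$ constant. We call it \defi{even} if $\sum\deg(M)x_M=0$. Pullback identifies $\HH^1(U,V)$ with the even elements. Every map from a torus to a genus $1$ curve is constant, so $E(W)=E(U)$ and $\tau^*\colon\HH^1(U,E)\to\HH^1(W,E)$ is injective.

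From now on, $S$ denotes a finite set of places that contains the archimedean and $2$-adic places and is large enough for the following to hold:
\begin{itemize}
\item $\Pic\calO_S=0$, and the residue fields of $\calO_S$ have more than $\sum\deg M$ elements;
\item the $L_M/k$ are unramified outside $S$, and the $\theta_M$ are $S$-integral;
\item the $\beta_M$, the differences of distinct roots of $\prod F_M(t,1)$, and the constants in the $\gamma_i-\gamma_j$ are $S$-units.
\end{itemize}
For $v\notin S$, let $\Omega_v\subset W(k_v)$ be the set of points for which $(\lambda,\mu)\in\calO_v^2$ is primitive, the $z_M$ are integral, and one of the following holds:
\begin{itemize}
\item all $z_M$ are units, or
\item there is exactly one pair $(M,\mathfrak P)$ such that $\mathfrak P\mid v$ is a prime of $L_M$ dividing $z_M$, and this prime has degree $1$ over $v$.
\end{itemize}
The set $\Omega_v$ is open and stable under $T(\calO_v)$. Units are norms in unramified extensions. Hence $\Omega_v$ is nonempty, and for each prime $\mathfrak P$ of $L_M$ of degree $1$ over $v$ it contains a point with $v_{\mathfrak P}(z_M)=1$.

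Let $w_S=(w_v)\in\prod_{v\in S}W(k_v)$. We say that $w\in W(k)$ is \defi{near} $w_S$ if it lies in a sufficiently small neighborhood of $w_v$ for finite $v\in S$, and in the connected component of $w_v$ for archimedean $v$. A torsor under $E$ over $W_{k_v}$ is smooth and proper, so it is trivial on an open and closed subset of $W(k_v)$. Thus any finite number of such conditions pass from $w_v$ to $w$, as do the square classes of finitely many invertible functions.

\begin{hyp}
For every $\beta$, every sufficiently large $S$, and every $w_S$, there are points $w\in W(k)$ arbitrarily near $w_S$ with the following property: $\lambda,\mu\in\calO_S$, each $z_M$ generates a prime ideal of $\calO_{L_M,S}$ of degree $1$ over $k$, and the places $q_M$ of $k$ below these ideals are distinct.
\end{hyp}

Such a point lies in $\Omega_v$ for all $v\notin S$. If $L_M=\kappa_M$ for all $M$, then (S) is a homogeneous form of Schinzel's hypothesis. In general we need Frobenius conditions as well. Frei, K\"onig, and Tinkov\'a have added such conditions to the asymptotic formula of Green, Tao, and Ziegler. Their result implies the following.

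\begin{theorem}[\cite{FKT}]\label{thm:FKT}
Let $\psi_1,\dots,\psi_n\colon\Z^2\to\Z$ be affine linear forms with pairwise independent linear parts, whose product has no fixed prime divisor. Let $\mathcal C\subset\R^2$ be a nonempty open convex cone on which the linear parts are positive. For each $i$, let $R_i/\Q$ be a finite Galois extension, with maximal abelian subextension $R_i^{\textup{ab}}$, and let $\sigma_i\in\Gal(R_i/\Q)$. Suppose that $\psi_i$ is constant and invertible modulo the conductor of $R_i^{\textup{ab}}$, with Artin symbol $\sigma_i|_{R_i^{\textup{ab}}}$. Then $\mathcal C$ contains $\gg N^2/(\log N)^n$ integer points of size at most $N$ at which every $\psi_i$ is a prime whose Frobenius in $R_i$ is conjugate to $\sigma_i$.
\end{theorem}

\begin{prop}\label{prop:S}
Suppose that $\calM\subset\PP^1(k)$. Then \textup{(S)} holds if $k=\Q$. It holds for every $k$ if $L_M=k$ for all $M$.
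\end{prop}

\begin{proof}
In the second case we need $\lambda,\mu\in\calO_S$, close to given values at the finite places of $S$, such that the $\lambda-\theta_M\mu$ generate distinct prime ideals of $\calO_S$ and have the same signs as the $\lambda_v-\theta_M\mu_v$ at each real place $v$. This is Kai's extension~\cite[Prop.~13.2]{Kai} of~\cite[Prop.~1.2]{HSW14} to number fields.

Now let $k=\Q$. Let $\mathfrak m$ be a modulus of $L_M$ made up of the real places and high powers of the primes above $S$. Let $R_M$ be the Galois closure over $\Q$ of the ray class field of $\mathfrak m$; it is unramified outside $S$. Let $\sigma_M\in\Gal(R_M/L_M)$ lift the inverse of the Artin symbol of the idele with components $z_{M,v}$ for $v\in S$ and $1$ elsewhere.

Put $\ell_M=(\lambda-\theta_M\mu)/\beta_M$, so that $\ell_M(w_v)=\N(z_{M,v})$. Let $D_M$ be the $S$-unit with the same sign and the same valuations in $S$ as $(\ell_M(w_v))_{v\in S}$. The pairs in $\calO_S^2$ that are close to $(\lambda_p,\mu_p)$ for all primes $p\in S$ form a coset of a lattice. On this coset, $\psi_M=\ell_M/D_M$ takes integer values and is a constant unit modulo a high power of each $p\in S$. By Artin reciprocity and its compatibility with norms, this residue class has symbol $\sigma_M|_{R_M^{\textup{ab}}}$. No prime $p\notin S$ is a fixed divisor of $\prod\psi_M$, since $p>\#\calM$.

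Apply Theorem~\ref{thm:FKT} to a small cone around $(\lambda_\infty,\mu_\infty)$. We obtain a pair $(\lambda,\mu)$ for which the $q_M=\psi_M(\lambda,\mu)$ are distinct primes with Frobenius conjugate to $\sigma_M$. So $L_M$ has a prime of degree $1$ above $q_M$ whose Frobenius in $R_M/L_M$ is $\sigma_M$. By the choice of $\sigma_M$, this prime has a generator $z_M$ in $\calO_{L_M,S}$ with $z_M/z_{M,v}\equiv1\pmod{\mathfrak m}$. The rational numbers $\N(z_M)$ and $\ell_M(\lambda,\mu)$ have the same sign and the same valuations, so they are equal. Thus $w=(\lambda,\mu,(z_M))\in W(\Q)$. The real points of $W$ over our cone with given signs of the $z_M$ form a connected set, so $w$ is near $w_S$.
\end{proof}

\section{Explicit computations of local conditions}\label{sec:local}

For $w\in W(k_v)$, let $\calK_v(w)\subset\HH^1(k_v,V)$ be the image of $E_{\tau(w)}(k_v)$. It is isotropic for $(\ ,\ )_v$.

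\begin{lemma}\label{lem:Kummer}
Let $v$ be a finite odd place, and evaluate the $\gamma_i$ at $w$. Renumber them so that $m=v(\gamma_1-\gamma_2)=v(\gamma_1-\gamma_3)\leq v(\gamma_2-\gamma_3)=m'$.
\begin{enumerate}
\item If $m$ is odd, then $\calK_v(w)$ is generated by the Kummer classes of $e_1$ and $e_2$.
\item If $m=m'$ is even, then $\calK_v(w)=\eps\otimes V$.
\item If $m<m'$, $m$ is even, and $\gamma_2-\gamma_1$ is a square, then
\[
\calK_v(w)=k_v^\times/2\otimes e_1=\{a: a^{e_1}=1\}.
\]
\item In the remaining case, $\calK_v(w)$ is generated by $\eps\otimes e_1$ and the Kummer class of $e_2$.
\end{enumerate}
In particular, $\calK_v(w)$ is determined by the valuations and square classes of the $\gamma_i-\gamma_j$.
\end{lemma}

\begin{proof}
The group $\calK_v(w)$ has order $4$, and the Kummer class $a$ of $e_i$ has $a^{e_j}=\gamma_i-\gamma_j$ for $j\neq i$. In case (1), the valuations show that the two classes are independent. In case (2) the curve has good reduction. In the other cases we may assume that $m=0$. If $v(x-\gamma_2)>0$, then $x-\gamma_1$ has the square class of $\gamma_2-\gamma_1$. Otherwise $(x-\gamma_2)(x-\gamma_3)$ is a square. Then $x-\gamma_1$ is a square and $v(x-\gamma_2)$ is even, so the class of $(x,y)$ lies in $\langle\eps\otimes e_1\rangle$. Now (3) and (4) follow by counting.
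\end{proof}

Let $a\in\HH^1(U,E)$, and let $Y\to\PP^1$ be its minimal regular model. If the fiber $Y_M$ is not multiple, then its geometric components of multiplicity $1$ form a torsor under the component group $\Phi_M$ of the N\'eron model of $E$. The class of this torsor is additive in $a$, which is why $\frakD$ is a group. Note that $\frakD\subseteq\HH^1(U,E)$.

\begin{lemma}\label{lem:criterion}
A class $a\in\HH^1(U,E)\{2\}$ lies in $\frakD$ if and only if, for almost all $v$, we have $a(w)=0$ for all $w\in\Omega_v$.
\end{lemma}

\begin{proof}
Spread out $Y$ over a ring of $S$-integers. Suppose that $a\in\frakD$ and $w\in\Omega_v$. The fiber of $Y$ over the reduction of $\tau(w)$ is split. For large $v$ it has a smooth rational point by the Lang--Weil estimates, and Hensel's lemma gives $a(w)=0$.

Suppose that $a\notin\frakD$. We claim that for some $M$, some $\sigma\in G_{L_M}$ fixes no geometric component of $Y_M$ of multiplicity $1$. This is clear if some $Y_M$ is multiple. Otherwise, choose $M$ so that $Y_M$ is not split over $L_M$. The group $G_{L_M}$ acts on $\Phi_M$ through a cyclic quotient: by $\pm1$ if the reduction is multiplicative, and trivially if it is additive, since then $\Phi_M\cong V$. If every $\sigma$ had a fixed point on the torsor, then the kernel of this action would act trivially on the torsor. A generator of the quotient, and hence all of $G_{L_M}$, would then have a fixed point. This proves the claim.

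There are infinitely many primes $\mathfrak P$ of $L_M$ of degree $1$ with Frobenius $\sigma$ on the set of components. Take $w\in\Omega_v$ with $v_{\mathfrak P}(z_M)=1$. Then $\tau(w)$ meets the closure of $M$ transversally, at a point over which the fiber is not split. For almost all such $\mathfrak P$, this implies $a(w)\neq0$ by~\cite[Thm.~2.8]{LS16}.
\end{proof}

\begin{remark}\label{rem:Br}
Restriction to the generic fiber gives a map $\Br X\to\HH^1(U,E)/\langle\xi\rangle$ with kernel $\Br X\cap\pi^*\Br K$. A class in $\Br X$ vanishes on $X(k_v)$ for almost all $v$. By Tate duality, its image then vanishes at every $t\in U(k_v)$ with $X_t(k_v)\neq\emptyset$. So if $\xi\in\frakD$, the $2$-primary part of the image lies in $\frakD/\langle\xi\rangle$.
\end{remark}

The next lemma supplies most of our auxiliary primes.

\begin{lemma}\label{lem:epoints}
Let $\mathcal B$ be a finite set of torsion elements of $\HH^1(W,E)$. There is a finite Galois extension $F/k$ that splits $T$ and has the following property. For each nonzero $e\in V$ and almost every place $p$ that splits completely in $F$, there is a $w\in\Omega_p$ such that
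\begin{enumerate}
\item $\lambda-\theta\mu$ is a square in $k_p$ for every root $\theta$ of $\prod F_M(t,1)$,
\item $b(w)=0$ for all $b\in\mathcal B$, and
\item $\calK_p(w)=k_p^\times/2\otimes e$.
\end{enumerate}
\end{lemma}

We call such a point an \defi{$e$-point}. Every $F_M$ is a square at an $e$-point.

\begin{proof}
By symmetry it suffices to treat $e=e_1$. Choose a root $\theta_0$ at which $\gamma_2-\gamma_3$ vanishes to higher order than $\gamma_1-\gamma_2$. Over $\kbar$, there is one equation of $W$ for each root $\theta$. It expresses $\lambda-\theta\mu$ as a constant times a product of conjugates of some $z_M$. Set $\mu=1$ and, in each equation, set all of these conjugates but one equal to $1$. This defines a curve in $W_{\kbar}$ with parameter $\lambda$.

Choose a smooth curve $Z$, finite over the $\lambda$-line, in whose function field the $\lambda-\theta$ are squares and the classes in $\mathcal B$ vanish. Choose $o\in Z$ above $\theta_0$. Take $F$ so that all of this is defined over $F$, and so that the constants in the $\gamma_i-\gamma_j$ are squares in $F$. If $F\subset k_p$, take a point of $Z(k_p)\setminus\{o\}$ very close to $o$, and let $w$ be its image in $W$. For almost all $p$, exactly one conjugate of one $z_M$ is a nonunit, so $w\in\Omega_p$. Properties (1) and (2) hold by construction, and (3) follows from Lemma~\ref{lem:Kummer}(3).
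\end{proof}

\begin{lemma}\label{lem:finite}
The group $\frakD[2]$ is finite.
\end{lemma}

\begin{proof}
Lift an element of $\frakD[2]$ to $\HH^1(U,V)$ and write it as $a+\sum F_M\otimes x_M$, with $a$ constant. Evaluate it at $e$-points and apply Lemma~\ref{lem:criterion}. This shows that $a^e$ is a square at almost all places that split completely in $F$. So $a^e$ is a square in $F$ for every $e$, which leaves finitely many possibilities for $a$.
\end{proof}

\section{The Cassels--Tate pairing in the family}\label{sec:CT}

In this section and the next we assume that $\frakD$ is finite. We use two standard descriptions of the Cassels--Tate pairing on an elliptic curve $A/k$; see~\cite[I.6.9, I.6.11, and the proof of I.6.17]{Mil06} and~\cite[\S12]{PS99}. First, let $a,b\in\Sha(A)$, let $Y$ be the torsor of $a$, and let $\alpha\in\Br Y$ lift the image of $b$ in $\HH^1(k,\Pic\overline{Y})$. Then, with a suitable sign convention,
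\begin{equation}\label{eq:CT1}
\langle a,b\rangle=\sum_v\inv_v\alpha(Q_v)\qquad\textup{for any }(Q_v)\in Y(\Ad_k).
\end{equation}
Second, if $b\in\Sha(A)$ equals $2b'$ for some $b'\in\HH^1(k,A)$, and if $c\in\Sel_2(A)$, then
\begin{equation}\label{eq:CT2}
\langle b,c\rangle=\sum_v(b',c)_v.
\end{equation}

Let $a,b\in\frakD$, and let $Y\to\PP^1$ be the minimal model of $a$. Since $U$ is isomorphic to an open subset of $\A^1$, the group $\HH^3(U,\G_m)$ is the sum of $\HH^3(k,\G_m)$ and of groups $\HH^3(\kappa_M,\Z)$. These all vanish for number fields. By the Leray spectral sequence, the image of $b$ in $\HH^1(U,\Pic_{Y_U/U})$ therefore lifts to a class $\alpha_{a,b}\in\Br Y_U$, which we fix.

Suppose that $w\in W(k_v)$ and $a(w)=b(w)=0$. Then $\alpha_{a,b}$ is constant on $Y_{\tau(w)}$, and we write $f_v^{a,b}(w)\in\Q/\Z$ for its invariant. This is a locally constant function of $w$.

\begin{lemma}\label{lem:residue}
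There are characters $\eta_M^{a,b}\in\HH^1(L_M,\Q/\Z)$ such that, for almost all $v$ and all $w\in\Omega_v$,
\begin{equation}\label{eq:residue}
f_v^{a,b}(w)=\sum_M\sum_{u\mid v}\inv_u\big(\eta_M^{a,b},z_M\big).
\end{equation}
Here $u$ runs over the places of $L_M$ above $v$.
\end{lemma}

\begin{proof}
If all $z_M$ are units, then both sides vanish for almost all $v$. For each $M$, let $Y_M^\circ$ be a geometrically integral component of the smooth locus of $Y_M\otimes L_M$. Let $\partial\in\HH^1(Y_M^\circ,\Q/\Z)$ be the pullback of the residue of $\alpha_{a,b}$. Suppose that $\mathfrak P$ divides $z_M$. For almost all $\mathfrak P$, every point $y$ of $Y_M^\circ$ over the residue field of $\mathfrak P$ lifts to $Y_{\tau(w)}(k_v)$. The usual formula for evaluating a ramified class~\cite[Cor.~2.4.3]{Har94} then gives
\[
f_v^{a,b}(w)=v_{\mathfrak P}(z_M)\,\partial(\Frob_y).
\]
Taking $v_{\mathfrak P}(z_M)=1$, we see that $\partial(\Frob_y)$ does not depend on $y$. If $\partial$ were geometrically nontrivial, this would contradict the Lang--Weil estimates for large $\mathfrak P$. So $\partial$ comes from $\HH^1(L_M,\Q/\Z)$, and the formula follows.
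\end{proof}

Enlarge $S$ so that, for all $v\notin S$, the elements of $\frakD$ vanish on $\Omega_v$ and~\eqref{eq:residue} holds for all $a,b\in\frakD$. Given $w_S$, define
\[
G=G(w_S)=\{b\in\frakD: b(w_v)=0\textup{ for all }v\in S\},
\]
and for $a,b\in G$ put
\[
B(a,b)=\sum_{v\in S}\Big(f_v^{a,b}(w_v)-\sum_M\sum_{u\mid v}\inv_u\big(\eta_M^{a,b},z_{M,v}\big)\Big).
\]
Neither $G$ nor $B$ changes if we add to $S$ a place $v$ with $w_v\in\Omega_v$.

\begin{prop}\label{prop:B}
Suppose that $w\in W(k)$ is near $w_S$ and lies in $\Omega_v$ for all $v\notin S$. Let $t=\tau(w)$. Then $G$ specializes into $\Sha(E_t)$, and $\langle a(t),b(t)\rangle=B(a,b)$ for all $a,b\in G$.
\end{prop}

\begin{proof}
The first statement holds by the choice of $S$ and the definition of $G$. By~\eqref{eq:CT1}, the pairing equals $\sum_v f_v^{a,b}(w)$. Apply~\eqref{eq:residue} outside $S$, and then the reciprocity law in each $L_M$.
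\end{proof}

The following proposition is the only place where the Brauer--Manin condition is used.

\begin{prop}\label{prop:BM}
Suppose that $\xi\in\frakD$. Let $(P_v)\in X(\Ad_k)^{\Br}$, and let $S_1$ be a finite set of places. There are a $\beta$ and points $w_v\in W(L,\beta)(k_v)$ for all $v$, with $\tau(w_v)$ as close as we like to $\pi(P_v)$ for $v\in S_1$, such that for all large $S$ we have
\[
\xi\in G(w_S)\quad\textup{and}\quad B(\xi,b)=0\textup{ for all }b\in G(w_S).
\]
\end{prop}

\begin{proof}
Choose finite extensions $L'_M/L_M$ that kill the characters $\eta_M^{\xi,b}$ for all $b\in\frakD$. Let $W'=W(L',1)$, a torsor over $U$ under a torus $T'$. Consider the finite subgroup of $\Br X_U$ generated by the $\alpha_{\xi,b}$ and by the classes $\pi^*([W']\cup\chi)$ for $\chi\in\HH^1(k,\widehat{T'})$. By Harari's formal lemma~\cite[Cor.~2.6.1]{Har94}, there is a point $(P'_v)\in X_U(\Ad_k)$ that is orthogonal to this subgroup and close to $(P_v)$ at $S_1$.

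The sequence $\HH^1(k,T')\to\bigoplus_v\HH^1(k_v,T')\to\Hom(\HH^1(k,\widehat{T'}),\Q/\Z)$ is exact. So the classes of the fibers of $W'$ over the $\pi(P'_v)$ come from a single class in $\HH^1(k,T')$. Thus all the $\pi(P'_v)$ lift to one twist $W(L',\beta)$. Taking norms from $L'_M$ to $L_M$, we obtain points $w_v\in W(L,\beta)(k_v)$ at which the algebras $(\eta_M^{\xi,b},z_M)$ are trivial. We have $\xi(w_v)=0$ for all $v$. For large $S$ and $b\in G(w_S)$, it follows that $B(\xi,b)=\sum_{v\in S}\inv_v\alpha_{\xi,b}(P'_v)=0$.
\end{proof}

To use~\eqref{eq:CT2} we must halve the elements of $G$. This need not be possible over $U$, but it is possible over $W$.

\begin{lemma}\label{lem:halves}
For each $b\in G$ there is a $b'\in\HH^1(W,E)$ with $2b'=\tau^*b$.
\end{lemma}

\begin{proof}
The obstruction to halving $b$ lies in $\HH^2(U,V)=(\Br U)[2]\otimes V$. Let $\omega\in(\Br U)[2]$ be one of its components. Since $\Pic W=0$, it suffices to show that $\tau^*\omega=0$ in $\Br W$. Note that $\omega(w)=0$ whenever $b(w)=0$.

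Let $\chi_M\in\HH^1(\kappa_M,\Z/2\Z)$ be the residue of $\omega$ at $M$. As $\infty\in U$, Faddeev's exact sequence gives $\sum\Cor_{\kappa_M/k}\chi_M=0$ and
\[
\tau^*\omega=\omega_0+\sum_M\Cor_{\kappa_M/k}(\chi_M,\lambda-\theta_M\mu),\qquad \omega_0\in\Br k.
\]
Evaluate this at points of $\Omega_v$ with $v_{\mathfrak P}(z_M)=1$. We find that $\chi_M(\Frob_{\mathfrak P})=0$ for almost all primes $\mathfrak P$ of $L_M$ of degree $1$. So $\chi_M$ dies in $L_M$, and the equations of $W$ show that $\tau^*\omega=\omega_0+\sum\Cor(\chi_M,\beta_M)$ is constant. For every place $v$, this constant vanishes at some point of $W(k_v)$, namely at $w_v$ or at any point of $\Omega_v$. Hence it is zero.
\end{proof}

On the other hand, passing to $W$ creates no new halves that are locally trivial.

\begin{lemma}\label{lem:descend}
Let $a\in\HH^1(W,E)$ satisfy $2a\in\tau^*\frakD$. If $a$ vanishes on $\Omega_v$ for almost all $v$, then $a\in\tau^*\frakD$.
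\end{lemma}

\begin{proof}
Lift $a$ to $\tilde a\in\HH^1(W,E[n])$, where $n\geq2$ is a power of $2$. The Leray spectral sequence for $\tau$ gives an exact sequence
\[
0\to\HH^1(U,E[n])\to\HH^1(W,E[n])\to\Hom_U(T[n],E[n]).
\]
Let $h$ be the image of $\tilde a$. Since $E(W)=E(U)$, the class $2\tilde a$ comes from $U$. So $2h=0$, and we may regard $h$ as a homomorphism from the cocharacter group of $T$ to $V$.

Let $e\neq0$, let $p$ be a large place as in Lemma~\ref{lem:epoints}, and let $w\in\Omega_p$ be an $e$-point. Identify the fiber of $\tau$ through $w$ with the split torus $T_{k_p}$. On this torus, $\tilde a-\tilde a(w)$ vanishes at the identity, so it is determined by its geometric class $h$. It is therefore the pushforward by $h$ of the squaring map $T\to T$. In particular, for any cocharacter $\nu$, the difference $\tilde a(\nu(\eps)w)-\tilde a(w)$ is the image of $\eps\otimes h(\nu)$.

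Both points lie in $\Omega_p$, where $a$ vanishes. So $\eps\otimes h(\nu)\in\calK_p(w)$, and hence $h(\nu)\in\langle e\rangle$. As $e$ was arbitrary, $h=0$. Thus $a$ comes from $\HH^1(U,E)\{2\}$, and Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

\section{Prescribing the Selmer group}\label{sec:Selmer}

Fix $\beta$, a large set $S$, and $w_S$, and let $G$ and $B$ be as in \S\ref{sec:CT}. Let $\widetilde G$ be the preimage of $G[2]$ in $\HH^1(U,V)$. It is an extension of $G[2]$ by $E(K)/2E(K)$.

\begin{theorem}\label{thm:control}
Assume \textup{(S)}, and let $\varphi_1,\dots,\varphi_r\in\Hom(G,\frac12\Z/\Z)$. There are a point $w\in W(k)$, arbitrarily near $w_S$, and classes $c_1,\dots,c_r\in\Sel_2(E_t)$, where $t=\tau(w)$, such that
\begin{enumerate}
\item[(a)] $G$ specializes into $\Sha(E_t)$, and $\langle a(t),b(t)\rangle=B(a,b)$ for $a,b\in G$;
\item[(b)] $\langle b(t),c_j\rangle=\varphi_j(b)$ for all $b\in G$ and all $j$;
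\item[(c)] specialization and the $c_j$ give an isomorphism $\widetilde G\oplus\F_2^r\to\Sel_2(E_t)$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We first choose the local components of the $c_j$, then construct the $c_j$ globally, and finally remove all other Selmer elements.

\subsection{Setup}
For $S'\supseteq S$, let
\[
\calV_{S'}=\Big(\calO_{S'}^\times/2\oplus\bigoplus_M\F_2\cdot F_M\Big)\otimes V\subset\HH^1(W,V),
\]
and let $\calV^0_{S'}$ be its subgroup of even elements. Let $b_1,\dots,b_g\in G$ lift a basis of $G/2G$, and choose halves $b'_i$ as in Lemma~\ref{lem:halves}. Apply Lemma~\ref{lem:epoints} to $\mathcal B=\{b'_i\}$ to obtain a field $F$. Enlarge $S$, choosing $w_v\in\Omega_v$ at the new places, so that
\begin{itemize}
\item $\widetilde G\subseteq\calV^0_S$, and $F/k$ is unramified outside $S$;
\item $e$-points exist at all places outside $S$ that split completely in $F$;
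\item for $v\notin S$, the $b'_i$ vanish at the points of $\Omega_v$ where all $z_M$ are units.
\end{itemize}
The last condition is obtained by spreading out the torsors $b'_i$. Now replace $F$ by $F(\sqrt{u}:u\in\calO_S^\times)$, which is still unramified outside $S$. From here on, $e$-points are taken only at places outside $S$ that split completely in this field. \emph{Then every element of $\calV_S$ and every $b'_i$ is trivial at every $e$-point.}

A \defi{datum} $D$ consists of a finite set $S'\supseteq S$ and points $w_v\in\Omega_v$ for $v\in S'\setminus S$. A \defi{realization} of $D$ is a point $w$ near $w_{S'}$ as in (S). Every realization satisfies (a), by Proposition~\ref{prop:B}. The curve $E_t$ has good reduction outside $S'$ and the $q_M$, and $F_M(w)$ generates the ideal $q_M$ of $\calO_{S'}$. So evaluation at $w$ identifies $\calV_{S'}$ with the classes in $\HH^1(k,V)$ that are unramified outside these places. In particular, it identifies $\Sel_2(E_t)$ with a subgroup of $\calV_{S'}$.

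\begin{lemma}\label{lem:indep}
Let $a\in\calV^0_{S'}$, $x\in V$, and $M\in\calM$. Whether $a(w)+\eps\otimes x$ lies in $\calK_{q_M}(w)$ does not depend on the realization $w$ of $D$. The answer is the same for realizations of a larger datum, provided that $\lambda-\theta_M\mu$ has even valuation at all places of $\kappa_M$ above the added places.
\end{lemma}

\begin{proof}
Let $R$ be the group of elements of even degree that are an $S'$-unit times a monomial in the $F_{M'}$. It contains the $\gamma_i-\gamma_j$. For $f\in R$, the valuation of $f(w)$ at $q_M$ is the exponent $m$ of $F_M$ in $f$. Suppose that $m$ is even, and let $f_M=(f/F_M^m)(\theta_M,1)$, an $S'$-unit of $\kappa_M$. Since $f/F_M^m$ has even degree, $f(w)$ is a square at $q_M$ if and only if $f_M$ is a square modulo the prime of $\kappa_M$ above $q_M$ that divides $\lambda-\theta_M\mu$. By reciprocity, this is equivalent to
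\[
\sum_{u\mid S'}(f_M,\lambda-\theta_M\mu)_u=0,
\]
a condition that depends only on $D$. Added places as in the statement contribute nothing to the sum.

So $D$ determines the map $R\to k_{q_M}^\times/2$, up to an isomorphism of the target that preserves valuations and hence fixes $\eps$. Now apply Lemma~\ref{lem:Kummer}.
\end{proof}

It follows that
\[
\Sigma(D)=\{a\in\calV^0_{S'}: a(w)\in\Sel_2(E_t)\}
\]
depends only on $D$. By (a), it contains $\widetilde G$.

We will also use the following form of Dirichlet's theorem. Recall that, for $S'\supseteq S$, the image of $\calO_{S'}^\times/2$ in $\prod_{v\in S'}k_v^\times/2$ is its own orthogonal complement.

\begin{lemma}\label{lem:Dirichlet}
Let $(f_v)\in\prod_{v\in S'}k_v^\times/2$ be orthogonal to $\calO_S^\times$. There are infinitely many places $p\notin S'$ that split completely in $F$ and have a generator $f$ in $\calO_{S'}$ with local classes $f_v$.
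\end{lemma}

\begin{proof}
Let $F'=k(\sqrt u:u\in\calO_{S'}^\times)$. The character $u\mapsto\sum(f_v,u)_v$ is an element $\sigma$ of $\Gal(F'/k)$. Since $F$ is unramified outside $S$, the field $F\cap F'$ is generated by square roots of $S$-units, and $\sigma$ is trivial on it. Choose $p$ that splits completely in $F$ and has Frobenius $\sigma$ in $F'$. If $\varpi$ generates $p$, then $(\varpi f_v)_v$ is orthogonal to $\calO_{S'}^\times$ by reciprocity. So it is the image of an $S'$-unit, by which we multiply $\varpi$.
\end{proof}

\subsection{Choosing the local components}\label{ss:local}
Let $\mathcal A=\calV_S\oplus\F_2^g$. For $a=(a_0,n)\in\mathcal A$, with $n_i\in\{0,1\}$, let $[a]\in\HH^1(W,E)$ be the sum of $\sum n_ib'_i$ and the image of $a_0$.

Consider triples $(v,w,c)$ with $c\in\calK_v(w)$, where either $v\in S$ and $w=w_v$, or $v\notin S$ and $w\in\Omega_v$. For such a triple, $2b'_i(w)=b_i(w)=0$. So $a\mapsto([a](w),c)_v$ is a linear form on $\mathcal A$. Let $\Lambda$ be the span of the forms that arise from a place of $S$, together with those that arise from infinitely many places.

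\begin{lemma}\label{lem:span}
Every linear form on $\mathcal A$ that vanishes on $\calV_S$ lies in $\Lambda$.
\end{lemma}

\begin{proof}
Let $a=(a_0,n)$ be annihilated by $\Lambda$; we must show that $n=0$. By Tate duality, $[a](w_v)=0$ for $v\in S$. There are only finitely many linear forms on $\mathcal A$, so Tate duality also shows that $[a]$ vanishes on $\Omega_v$ for almost all $v$. By Lemma~\ref{lem:descend}, $[a]=\tau^*b$ for some $b\in\frakD$, and then $b\in G$. Hence $\sum n_ib_i=2b\in2G$, so $n=0$.
\end{proof}

Apply the lemma to each of the forms $(a_0,n)\mapsto\sum n_i\varphi_j(b_i)$, never using the same place outside $S$ twice. We obtain a finite set $P$ of places outside $S$, points $w_v\in\Omega_v$ for $v\in P$, and classes $c_{j,v}\in\calK_v(w_v)$ for $v\in S\cup P$, such that
\begin{equation}\label{eq:sums}
\sum_{v\in S\cup P}(a(w_v),c_{j,v})_v=0\ \textup{ for all }a\in\calV_S,
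\qquad
\sum_{v\in S\cup P}(b'_i(w_v),c_{j,v})_v=\varphi_j(b_i).
\end{equation}

We make two additions to $P$, neither of which affects~\eqref{eq:sums}.
\begin{enumerate}
\item[(i)] For each $a\in\calV^0_S$ whose image in $\HH^1(U,E)$ is not in $\frakD$, add a place $v$ and a point $w_v\in\Omega_v$ with $a(w_v)\notin\calK_v(w_v)$. These exist by Lemma~\ref{lem:criterion}. Put $c_{j,v}=0$ for all $j$.
\item[(ii)] For each $j$, add a place $s_j$ with an $e_3$-point. Put $c_{j,s_j}=\varpi\otimes e_3$, with $\varpi$ a uniformizer, and $c_{i,s_j}=0$ for $i\neq j$.
\end{enumerate}

Write $c_{j,v}=f_{j,v}\otimes e_1+g_{j,v}\otimes e_2$, and set
\[
m_{ij}=\sum_{v\in S\cup P}(f_{i,v},g_{j,v})_v.
\]
We need all $m_{ij}$ to vanish. Since $\calK_v(w_v)$ is isotropic, $m_{ij}=m_{ji}$. Next, any $c=f\otimes e_1+g\otimes e_2$ in $\calK_v(w_v)$ is represented by $g=x-\gamma_1$ and $f=x-\gamma_2$ for some point $(x,y)\notin V$. Put $\delta=\gamma_2-\gamma_1=g-f$. The Steinberg relation $(g/\delta,-f/\delta)_v=0$ gives
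\[
(f,g)_v=\big((-\delta)\otimes e_1+\delta\otimes e_2,\ c\big)_v.
\]
The first argument on the right is the value at $w_v$ of a fixed element of $\calV_S$. So $m_{jj}=0$ by~\eqref{eq:sums}. Finally, if $i<j$ and $m_{ij}\neq0$, replace $c_{i,s_j}$ by $\eps\otimes e_3$. This changes $m_{ij}$ and $m_{ji}$ and no other entry, and it preserves~\eqref{eq:sums}. We may therefore assume that $m_{ij}=0$ for all $i$ and $j$.

\subsection{Constructing the classes $c_j$}\label{ss:global}
By~\eqref{eq:sums}, the families $(f_{j,v})_v$ and $(g_{j,v})_v$ are orthogonal to $\calO_S^\times$. Apply Lemma~\ref{lem:Dirichlet} to $S\cup P$. This gives distinct places $p_j$, with generators $f_j$ whose local classes are the $f_{j,v}$. Apply it again to $S\cup P\cup\{p_1,\dots,p_r\}$. This gives distinct places $p'_j$, with generators $g_j$ that have local classes $g_{j,v}$ on $S\cup P$ and are squares at all the $p_i$. By reciprocity, $(f_i,g_j)_{p'_j}=m_{ij}=0$, so every $f_i$ is a square at every $p'_j$. Define
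\[
c_j=f_j\otimes e_1+g_j\otimes e_2,\qquad C=\langle c_1,\dots,c_r\rangle\subset\HH^1(k,V).
\]
Their ramification at the $s_j$ shows that the $c_j$ are independent modulo $\calV_S$.

Let $D_1$ be the datum given by the points already chosen on $P$, an $e_1$-point at each $p_j$, and an $e_2$-point at each $p'_j$. Then each $c_j$ lies in $\calK_v(w_v)$ at every place $v$ of $D_1$. Call a datum \defi{good} if it is obtained from $D_1$ by adding places $p$ of the following two kinds:
\begin{itemize}
\item $w_p$ is an $e$-point for some $e$, and all $c_j^e$ are squares at $p$;
\item all $c_j$ are trivial at $p$.
\end{itemize}

\begin{lemma}\label{lem:good}
Let $D$ be a good datum. Then $\Sigma(D)\cap(\calV_S+C)=\widetilde G\oplus C$, and every realization of $D$ satisfies \textup{(b)}.
\end{lemma}

\begin{proof}
Let $w$ be a realization and let $x\in V$. Apply reciprocity to $F_M(w)\otimes x$ and $c_j$. The places of $S\cup P$ contribute a total of zero, by~\eqref{eq:sums}. At every other place of $D$, one of the two classes is trivial. Outside $D$, only $q_M$ can contribute. Since $c_j$ is unramified at $q_M$ and $x$ is arbitrary, $c_j$ is trivial at $q_M$. Hence $c_j\in\Sel_2(E_t)$.

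If $a\in\Sigma(D)\cap\calV_S$, then the image of $a$ in $\HH^1(U,E)$ lies in $\frakD$ by (i) of \S\ref{ss:local}. It then lies in $G$, by the local conditions at $S$. This proves the first statement.

Now compute $\langle b_i(t),c_j\rangle=\sum_v(b'_i(w),c_j)_v$ using~\eqref{eq:CT2}. At every place outside $S\cup P$, either $b'_i(w)$ or $c_j$ is trivial. For $v\in S\cup P$, choose $y\in\HH^1(k_v,V)$ lifting $b'_i(w_v)$. The torsor $b'_i-y$ is trivial at $w_v$, and hence at $w$. So the term at $v$ equals $(y,c_j)_v=(b'_i(w_v),c_{j,v})_v$. By~\eqref{eq:sums}, the sum is $\varphi_j(b_i)$. The $b_i$ generate $G$, so (b) follows.
\end{proof}

\subsection{Removing the other even elements}\label{ss:kill}
Here we change one local condition at a time, as in~\cite{CSS98} and~\cite{MR10}. Let $D$ be a good datum, with set of places $S'$, and suppose that $a\in\Sigma(D)$ is not in $\calV_S+C$. Let $a_1\in\HH^1(k,V)$ be the constant part of $a$. At $s_j$, the local condition gives $a_1\in k_{s_j}^\times/2\otimes e_3$. After adding an element of $C$ to $a$, we may therefore assume that $a_1$ is unramified at every $s_j$.

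Let $e\in\{e_1,e_2\}$, and suppose that $a_1^e$ is a square in $F_e=F(\sqrt{c_1^e},\dots,\sqrt{c_r^e})$. Then, for some $c\in C$, the class $(a_1+c)^e$ is a square in $F$, so it has even valuation outside $S$. The valuations at the $s_j$ force $c=0$. This cannot happen for both $e_1$ and $e_2$, since $a_1\notin\calV_S$. So, for one such $e$, there is a place $p\notin S'$ that splits completely in $F_e$ and at which $a_1^e$ is not a square. Add $p$ to $D$ with an $e$-point. This gives a good datum $D'$.

Let $w$ realize $D'$. By Lemma~\ref{lem:indep}, an element of $\calV^0_{S'}$ satisfies the local conditions of $E_t$ away from $p$ if and only if it lies in $\Sigma(D)$. In particular, reciprocity gives $(a(w),y)_p=0$ for every $y\in\Sel_2(E_t)$. At $p$ we have $y=f\otimes e$ for some $f$, while $a(w)^e=\eps$. So $f$ has even valuation, and $y$ is unramified at $p$. It follows that $\Sigma(D')\subseteq\Sigma(D)$. Moreover $a\notin\Sigma(D')$, since $a$ fails the local condition at $p$.

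After finitely many such steps, Lemma~\ref{lem:good} shows that we have a good datum $D$ with
\begin{equation}\label{eq:minimal}
\Sigma(D)=\widetilde G\oplus C.
\end{equation}

\subsection{Removing the elements that are not even}
Lemma~\ref{lem:indep} does not apply to these elements, whose local conditions involve the Jacobi symbol of $\lambda$ and $\mu$. We exclude them by reciprocity instead. An \defi{$e$-test} for $D$ is an element $a\in\calV^0_{S'}$ such that, for a realization $w$,
\[
a(w)\in\calK_v(w)\textup{ for all }v\in S',\qquad a(w)+\deg(M)\,(\eps\otimes e)\in\calK_{q_M}(w)\textup{ for all }M.
\]
By Lemma~\ref{lem:indep}, this property does not depend on $w$. Suppose that an element of $\calV_{S'}$ with nonconstant part $\sum F_M\otimes x_M$ specializes into $\Sel_2(E_t)$. Pairing it with an $e$-test and summing over all places shows that $\sum\deg(M)x_M$ is orthogonal to $e$. So if $D$ has both an $e_1$-test and an $e_2$-test, then every Selmer element is even.

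Suppose that $D$ is good, satisfies~\eqref{eq:minimal}, and has no $e$-test. By Lemma~\ref{lem:Dirichlet}, there is a place $p\notin S'$ that splits completely in $F$ and has a generator $\varpi$ that is a square at all places of $S'$. By reciprocity, all $S'$-units are squares at $p$. Take an $e$-point at $p$, and translate it by an element of $T(\calO_p)$ that multiplies $(\lambda,\mu)$ by $\eps$. Such an element exists because $p$ splits completely in the $L_M$. Adding $p$ with this point gives a good datum $D'$, to which the last sentence of Lemma~\ref{lem:indep} applies.

Let $w$ realize $D'$. The square class of $F_M(w)$ at $p$ is $\eps^{\deg M}$. So all elements of $\calV^0_{S'}$ are trivial at $p$, and any test for $D$ is a test for $D'$. Reciprocity for $\varpi$ and $F_M(w)$ shows that the square class of $\varpi$ at $q_M$ is $\eps^{\deg M}$. Hence $\varpi\otimes e$ is an $e$-test for $D'$.

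Any element of $\Sigma(D')$ has the form $a+\varpi\otimes x$ with $a\in\calV^0_{S'}$, and the local condition at $p$ gives $x\in\langle e\rangle$. If $x=e$, then $a$ is an $e$-test for $D$, contrary to our assumption. So $\Sigma(D')=\Sigma(D)$.

Doing this for $e_1$ and then for $e_2$, we obtain a good datum that satisfies~\eqref{eq:minimal} and has both tests. Any realization of it satisfies (a), (b), and (c). This proves Theorem~\ref{thm:control}.\qed

\begin{remark}\label{rem:infinite}
The case $r=0$ shows that $B$ is bilinear and alternating. Also, we may add to $S$ a place $v$ with any $w_v\in\Omega_v$. So $t$ can be chosen outside any given finite set.
\end{remark}

\section{Rational points and ranks}\label{sec:proofs}

Let $t$ be as in Theorem~\ref{thm:control}. Write $\rho=\rank E(K)$, let $\rho_t$ be the corank of $\Sel_{2^\infty}(E_t)$, and let $Q_t$ be the quotient of $\Sha(E_t)\{2\}$ by its maximal divisible subgroup. We have $\dim\Sel_2(E_t)=2+\rho_t+\dim Q_t[2]$, so (c) gives
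\begin{equation}\label{eq:count}
\rho_t+\dim Q_t[2]=\rho+\dim G[2]+r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:S}, we may assume (S). The group $\frakD$ is finite by~\eqref{eq:cyclic} and Lemma~\ref{lem:finite}. Choose $\beta$, $S$, and $w_S$ as in Proposition~\ref{prop:BM}.

We claim that $G=\langle\xi'\rangle\oplus G_1$, with $\xi\in\langle\xi'\rangle$ and $2G_1=0$. Since $2G$ is cyclic, any element $\xi'$ of maximal order has a complement that is killed by $2$. If $\xi\in2G$, then $\xi\in\langle\xi'\rangle$. Otherwise~\eqref{eq:cyclic} gives $2G\subseteq\langle2\xi\rangle$, so $\xi$ itself has maximal order. This proves the claim.

Let $a_1,\dots,a_r$ be a basis of the radical of $B|_{G_1}$. Choose $\varphi_j$ with $\varphi_j(\xi')=0$ and $\varphi_j(a_i)=\frac12\delta_{ij}$, and apply Theorem~\ref{thm:control}. Since $\xi\in G$, statement (1) holds.

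Pull back the Cassels--Tate pairing to $H=G_1\oplus\F_2^r$. Suppose that $x+\sum n_jc_j$ lies in the kernel of this form. Pairing with $a_j$ gives $n_j=0$. So $x$ lies in the radical of $B|_{G_1}$, and pairing with the $c_j$ gives $x=0$. Thus the form on $H$ is nondegenerate, whatever the values of $\langle c_i,c_j\rangle$ may be. So $H$ injects into $\Sha(E_t)$, and
\[
\Sha(E_t)\{2\}=H\oplus H^\perp.
\]
By (c), $H$ has index at most $2$ in $\Sha(E_t)[2]$. The quotient of $H^\perp$ by its maximal divisible subgroup is therefore cyclic. It carries a nondegenerate alternating form, so it is trivial. Thus $H^\perp$ is divisible.

Now $\xi(t)$ is orthogonal to $G_1$ by Proposition~\ref{prop:BM}, and to the $c_j$ because $\varphi_j(\xi)=0$. So $\xi(t)\in H^\perp$, which is statement (2). Since $Q_t\cong H$, equation~\eqref{eq:count} gives $\rho_t=\rho+1$, which is statement (3). There are infinitely many such $t$ by Remark~\ref{rem:infinite}. If $\Sha(E_t)\{2\}$ is finite, then $X_t\cong E_t$ has positive rank, and the last assertion follows.
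\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Q}]
If $\xi=0$, then $X$ has a section. Otherwise, in case (1), the fibers given by Theorem~\ref{thm:main} have Selmer corank $1$, and~\cite{OA} applies.

For (2), it suffices to show that $\HH^1(U,E^d[2^\infty])$ is killed by $2$. Indeed, then $E^d(K)$ is finite and $2\frakD=0$ for every fibration in question, so (1) applies. The Galois module $\HH^1(\overline U,E[2^\infty])[4]$ is finite. Exclude the finitely many $d$ for which $\sqrt d$ lies in its splitting field. For the other $d$, some element of $G_\Q$ acts by $-1$ on $\HH^1(\overline U,E^d[2^\infty])[4]$.

So if $a\in\HH^1(U,E^d[2^\infty])$, then its restriction to $\overline U$ is killed by $2$, and hence comes from $\HH^1(\overline U,V)$. As $\calM\subset\PP^1(\Q)$, the map $\HH^1(U,V)\to\HH^1(\overline U,V)$ is surjective. Thus $a$ is the sum of a class from $\HH^1(U,V)$ and a class from $\HH^1(\Q,E^d(\overline{\Q}(t))\{2\})=\HH^1(\Q,V)$. Both are killed by $2$.
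\end{proof}

\begin{remark}
Here is a family to which Corollary~\ref{cor:Q}(2) applies. Fix distinct integers $f,g>6$, let $R(t)=(t-f^2)(t-g^2)$, and consider the K3 surfaces
\[
y_0^2-R(t)(t-1)(t-36)=my_1^2,\qquad y_0^2-R(t)(t-4)(t-9)=dmy_2^2.
\]
The Jacobian is $y^2=x\big(x-dR(t)(t-1)(t-36)\big)\big(x-dR(t)(t-4)(t-9)\big)$. It has fibers of type $I_2$ at $0,1,4,9,36,\infty$, and of type $I_0^*$ at $f^2$ and $g^2$. The latter rule out points of order $4$. So, for all but finitely many squarefree $d$ and for every $m\in\Q^\times$, the Brauer--Manin obstruction decides whether there is a rational point.

The class $t\otimes(0,0)$ lies in $\frakD$ for all $d$ and $m$. Indeed, at $0$ and $\infty$ the field $L_M$ must contain $\sqrt d$, and over that field the reduction is split multiplicative. At the other singular fibers $t$ is a square. If the Jacobian has no section of infinite order over $\overline{\Q}$, then this class gives a nonzero element of $\Br\overline{X}$, and Condition (D) fails for every member of the family.
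\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $L_M=k$ and $\beta_M=1$, so that (S) holds by Proposition~\ref{prop:S}. Over $\kbar$, the classes of torsors without multiple fibers form a group isomorphic to $\Br\overline X$ \cite[\S4]{Gro68}. So there is a map $\frakD\to(\Br\overline X)^{G_k}\{2\}$ whose kernel lies in $\HH^1(k,E(\kbar(t)))$. This last group has finite exponent, since $E(\kbar(t))$ is finitely generated. Together with Lemma~\ref{lem:finite}, this shows that $\frakD$ is finite. Choose a large $S$, and choose $w_S$ above the local points that we wish to approximate.

Let $g=\dim G/2G=\dim G[2]$. Choose a surjection $\Z_2^g\to G$, lift $B$ to an alternating form $\Z_2^g\times\Z_2^g\to\Q_2$, and put this form in block diagonal shape. We obtain generators
\[
x_1,y_1,\dots,x_m,y_m,\ a_1,\dots,a_r\qquad(2m+r=g)
\]
of $G$ such that $B(x_i,y_i)\neq0$ and all other pairs are orthogonal. Let $\varphi_j$ take the value $\frac12$ on $a_j$ and $0$ on the other generators, and apply Theorem~\ref{thm:control}.

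Consider a relation in $Q_t$ among these $g$ generators and $c_1,\dots,c_r$. Pairing with $a_j$ shows that the coefficient of $c_j$ is even, so these terms vanish. Pairing with $c_j$ then shows that the coefficient of $a_j$ is even. Pairing with $y_i$ and $x_i$ shows the same for the coefficients of $x_i$ and $y_i$. Hence $\dim Q_t[2]\geq g+r$, and~\eqref{eq:count} gives $\rho_t\leq\rho$.

On the other hand, (c) shows that $E(K)/2E(K)$ injects into $E_t(k)/2E_t(k)$, so $\rank E_t(k)\geq\rho$. Therefore $\rank E_t(k)=\rho_t=\rho$, and $\Sha(E_t)\{2\}$ is finite.
\end{proof}

\end{document}
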